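\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\e}{\epsilon}
\newcommand{\dd}{\partial}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Sd}{Sd}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}

\title{Exotic Poincar\'e duality for hyperbolic complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every even dimension $n\ge4$ we construct uniformly contractible
hyperbolic complexes of bounded geometry that satisfy Poincar\'e duality
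with bounded control and have any prescribed index in $1+8\IZ$. If the
index is not $1$, the complex is not quasi-isometric to any uniformly
contractible manifold, even after multiplication by $\IR^m$. So the large
scale form of Wall's conjecture on Poincar\'e duality groups is false in
all dimensions $\ge4$.
\end{abstract}

\maketitle

\section{Introduction}

Wall's conjecture predicts that every finitely presented Poincar\'e duality
group is the fundamental group of a closed aspherical manifold. It is the
existence counterpart of the Borel conjecture. The equivariant covers of
Bartels, L\"uck and Reich \cite{BLR1} led to the Farrell--Jones conjecture
for hyperbolic groups \cite{BLR2,BL}. From this Bartels, L\"uck and
Weinberger \cite{BLW} deduced that a hyperbolic Poincar\'e duality group of
dimension $\ge6$ is the fundamental group of a closed aspherical ANR
homology manifold. What remains is a single integer, Quinn's index
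\cite{Q1}. It lies in $1+8\IZ$, and a manifold exists if and only if it is
$1$. By \cite{BLW} the index is a quasi-isometry invariant of such groups,
and it is $1$ when the boundary is a sphere.

One may therefore hope that the large scale geometry behind the
Farrell--Jones conjecture also forces the index to be $1$. We show that it
does not.

Recall that a metric space is \emph{uniformly contractible} if for every
$R$ there is $R'$ such that each ball of radius $R$ is null-homotopic in
the concentric ball of radius $R'$.

\begin{definition}\label{def:bpc}
Let $Y$ be a locally finite, finite dimensional simplicial complex with a
proper metric in which the simplices have uniformly bounded diameter. Let
$C_*(Y)$ denote its chains and $C^*(Y)$ its finitely supported cochains. A
homomorphism between these groups is \emph{bounded} if its matrix entries
vanish for all pairs of simplices that are sufficiently far apart. We call
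$Y$ a \emph{bounded Poincar\'e complex of dimension $n$} if it carries a
locally finite $n$-cycle $[Y]$ such that
\[
-\cap[Y]\colon C^{n-*}(Y)\to C_*(Y)
\]
has a bounded chain homotopy inverse, with bounded chain homotopies.
\end{definition}

Oriented PL manifolds and universal covers of finite Poincar\'e complexes
are examples. A uniformly contractible, uniformly locally finite example is
a coarse $PD(n)$ space in the sense of Kapovich and Kleiner \cite{KK}.

A \emph{coarse coordinate} on $Y$ is a proper continuous map
$p\colon Y\to\IR^n$ that takes uniformly bounded families of sets to
uniformly bounded families. It has a degree $\deg p$ and a signature
$\sign_p(Y)\in\IZ$, see Section~\ref{sec:duality}. We say that $Y$
\emph{has index $i$} if
\[
\sign_p(Y)=i\cdot\deg p
\]
for all coarse coordinates $p$, and $\deg p\ne0$ for at least one of them.
This is the large scale version of Quinn's index, compare \cite{FP}.

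\begin{theorem}\label{thm:main}
Let $n\ge4$ be even and let $i\in1+8\IZ$. There is a uniformly locally
finite $n$-dimensional simplicial complex $X$ which, with its path metric,
has the following properties:
\begin{enumerate}
\item $X$ is hyperbolic in the sense of Gromov;
\item $X$ is uniformly contractible;
\item $X$ is a bounded Poincar\'e complex of dimension $n$;
\item $X$ has index $i$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $X$ be the complex constructed for $i\ne1$, and let $m\ge0$. Then
$X\times\IR^m$ is not coarsely equivalent to any uniformly contractible
topological manifold without boundary that carries a proper metric. In
particular, for every $n\ge4$ there is a uniformly contractible coarse
$PD(n)$ space of bounded geometry and finite asymptotic dimension that has
no such manifold model.
\end{corollary}

We do not settle Wall's conjecture for groups, since our complexes come
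with no cocompact group action. The theorem shows that a proof, even for
hyperbolic groups, has to use the action in an essential way. Hyperbolicity,
bounded geometry, finite asymptotic dimension and duality do not suffice.

The closest earlier result is the existence of compact ANR homology
manifolds of any index in $1+8\IZ$, due to Bryant, Ferry, Mio and
Weinberger \cite{BFMW}. Their spaces are limits of Poincar\'e complexes with
improving control. We borrow from them the idea of inserting an
$E_8$-obstruction at every scale and cancelling it against the next one. In
\cite{BFMW} each scale is chosen after the previous one, with no uniform
bound, so coning off such a space is not known to give both bounded
geometry and uniform contractibility. The exotic uniformly contractible
manifolds of Dranishnikov, Ferry and Weinberger \cite{DFW} also lack
bounded geometry. Our construction repeats a single step with fixed
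constants, and it uses neither controlled surgery nor the Whitney trick.

For hyperbolic groups in dimension three the obstruction vanishes
\cite{FLW}. In dimension four a counterexample to Wall's conjecture has
been announced in \cite{OAI}; as far as we know, no Poincar\'e duality
group of index $\ne1$ has been found. Quinn \cite[Section~3]{Q2} doubted
that exotic examples are compatible with nonpositive curvature. On the
large scale they are: by \cite{BS}, our complexes are quasi-isometric to
convex subsets of real hyperbolic spaces.

The proof has two parts. First, a local rule assigns to every triangulated
manifold $W$ a quadratic form whose class is a multiple of the signature
class of $W$. Second, we build a manifold $W$ whose intersection form is
equivalent to the form that this rule assigns to $W$ itself. Coning off the
homology of $W$ then subtracts a multiple of its own signature class.

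\begin{convention}\label{conv}
From now on $n=2k\ge4$, $d=n-1$ and $\e=(-1)^k$. We fix an even unimodular
symmetric form $E=(\IZ^e,q+q^T)$. The \emph{degree} of a triangulated
manifold at a point is the number of top simplices containing that point.
Complexes built below carry the path metric in which all simplices are
regular with unit edges. The letter $c$ denotes constants depending only on
$n$, and $C$ denotes constants depending only on $n$ and $E$. Their values
may change from line to line.
\end{convention}

\subsection{Local forms}

A bounded Poincar\'e complex $Y$ has a signature class
$\sigma(Y)\in L_n(Y)$. An $\e$-symmetric matrix $\lambda$ over $Y$ that is
bounded and has a bounded inverse has a class $[\lambda]\in L_n(Y)$. These
notions are recalled in Section~\ref{sec:duality}.

\begin{proposition}\label{prop:local}
For every $\Delta$ there are a number $R_0=R_0(n,\Delta,E)$ and a rule with
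the following properties. Let $W$ be an oriented triangulated PL
$n$-manifold without boundary, of degree $\le\Delta$, with totally ordered
vertices. The rule yields a set $I$, a simplex $s(a)$ of $W$ for each
$a\in I$, and an integer matrix $(\psi_{ab})_{a,b\in I}$ such that:
\begin{enumerate}
\item each simplex carries at most $R_0$ indices, $|\psi_{ab}|\le R_0$, and
$\psi_{ab}=0$ if $s(a)$ and $s(b)$ are more than $R_0$ apart;
\item the indices at a simplex, with their rows and columns, depend only on
the oriented and ordered $R_0$-neighborhood of that simplex;
\item $\lambda(W,E):=\psi+\e\psi^T$ has a bounded inverse over $\IZ$;
\item $[\lambda(W,E)]=\sign(E)\cdot\sigma(W)$.
\end{enumerate}
\end{proposition}

This is proved in Section~\ref{sec:forms}.

\subsection{A manifold that contains its own form}

\begin{theorem}\label{thm:W}
There is $\Delta=\Delta(n)$ such that for every $E$ there are a manifold
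$W$ as in Proposition~\ref{prop:local} and simplicial maps
$f_v\colon\Sigma_v\to W$, $v\in J$, from oriented triangulated $k$-spheres,
with the following properties:
\begin{enumerate}
\item the number of simplices of $\Sigma_v$, and the number of $f_v$ whose
image meets a given simplex, are uniformly bounded;
\item the intersection matrix $\mu$ of the $f_v$ has a bounded inverse over
$\IZ$, and $[\mu]=[\lambda(W,E)]$;
\item $W$ is hyperbolic and has a coarse coordinate of degree one;
\item the complex $X$ obtained from $W$ by attaching the simplicial mapping
cones of the $f_v$ is uniformly contractible.
\end{enumerate}
\end{theorem}

Assertion (ii) looks circular. Handles that realize the form add simplices,
and these add to the form. We build $W$ in concentric slabs and realize the
form of each slab in the next one. The next slab is exponentially larger,
so it has room, as in the Ponzi schemes of Block and Weinberger \cite{BW}.
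This is the step that has no evident analogue for a cocompact action. The
main task is to make $\Delta$ independent of $R_0$, which in turn depends
on $\Delta$.

The manifold is constructed in Section~\ref{sec:construction}, using
Sections~\ref{sec:forms} to~\ref{sec:gp}. Assertions (iii) and (iv) are
proved in Section~\ref{sec:geometry}.

\subsection{Construction of the complex}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $E$ be a sum of copies of $E_8$ or $-E_8$ with $\sign(E)=1-i$. Take $W$
and $X$ from Theorem~\ref{thm:W}. The cones are attached along uniformly
bounded sets. Hence $X$ is uniformly locally finite and $W\to X$ is a
quasi-isometry, so $X$ is hyperbolic. It is uniformly contractible by
Theorem~\ref{thm:W}~(iv).

By Lemma~\ref{lem:split}, $X$ is a bounded Poincar\'e complex whose
fundamental cycle is $[W]$, and
\begin{equation}\tag{$*$}
\sigma(X)=\sigma(W)-[\mu]=(1-\sign E)\,\sigma(W)=i\cdot\sigma(W).
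\end{equation}
As $W$ is a manifold, Theorem~\ref{thm:ranicki} gives
$\sign_p(X)=i\cdot\deg p$ for every coarse coordinate $p$ on $X$. The coarse
coordinate of degree one on $W$ extends over the cones.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Multiplying $(*)$ by $\sigma(\IR^m)$ shows in the same way that
$X\times\IR^m$ has index $i$. Suppose that it is coarsely equivalent to a
uniformly contractible manifold $M$. Then $M$ is contractible and
non-compact, so it has a PL structure; see \cite{KS}, and
\cite[Section~8.2]{FQ} in dimension four. Triangulate $M$ with simplices of
diameter $\le1$. By Lemma~\ref{lem:invariance}, $M$ has index $i$. This
contradicts Theorem~\ref{thm:ranicki}. The asymptotic dimension of $X$ is
finite by \cite{Roe}.
\end{proof}

\section{Bounded Poincar\'e duality}\label{sec:duality}

Let $Z$ be a proper metric space and let $R$ be $\IZ$ or $\IR$. The objects
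of the bounded category $\calc_Z(R)$ are free $R$-modules whose basis
elements are located at points of $Z$, finitely many in each bounded set.
The morphisms are the bounded matrices, and transposition is an involution.
We write $L_n(Z)$ for the symmetric $L$-group of the idempotent completion
of $\calc_Z(\IR)$, see \cite{R2,R3}. A coarse equivalence induces an
isomorphism on these groups.

Since $2$ is invertible in $\IR$, a bounded chain equivalence
$\varphi\colon D^{n-*}\to D$ that is boundedly homotopic to its dual
$T\varphi$ determines a class in $L_n(Z)$. This class depends only on the
homotopy class of $\varphi$. Cap product with $[Y]$ defines $\sigma(Y)$. A
nonsingular $\e$-symmetric form $\lambda$, placed in degree $k$, defines
$[\lambda]$. Other sign conventions only replace $E$ by $-E$ in what follows.

\begin{theorem}[{\cite{R3}, see also \cite{FP}}]\label{thm:ranicki}
For every $l$, iterated splitting along the coordinate hyperplanes is an
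isomorphism from $L_l(\IR^l)$ to the Witt group $\IZ$ of the real numbers.
If $M$ is an oriented PL $l$-manifold and $p\colon M\to\IR^l$ is a coarse
coordinate, it takes $p_*\sigma(M)$ to the signature of the transverse
preimage of a point, that is, to $\deg p$.
\end{theorem}

For a bounded Poincar\'e complex $Y$ we define $\sign_p(Y)$ as the integer
corresponding to $p_*\sigma(Y)$.

\begin{lemma}\label{lem:invariance}
Let $Y$ and $Y'$ be coarsely equivalent, uniformly contractible bounded
Poincar\'e complexes. Then they have the same dimension. If $Y$ has index
$i$, so does $Y'$.
\end{lemma}

\begin{proof}
By induction over skeleta, the coarse equivalence lies at bounded distance
from a homotopy equivalence $f$ whose homotopies have uniformly bounded
tracks. By duality the locally finite homology of $Y$ is concentrated in
its dimension, where it is infinite cyclic with generator $[Y]$. The same
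holds for $Y'$. So the dimensions agree and $f_*[Y]=\pm[Y']$. Cap products
are natural up to bounded homotopy, hence $f_*\sigma(Y)=\pm\sigma(Y')$ with
the same sign. Now compose coarse coordinates with $f$ and its inverse.
\end{proof}

\begin{lemma}\label{lem:split}
Let $W$ be an oriented PL $n$-manifold, and let the maps $f_v$ satisfy
Theorem~\ref{thm:W}~(i). Suppose that their intersection matrix $\mu$ has a
bounded inverse over $\IZ$. Then the union $X$ of $W$ and the mapping cones
is a bounded Poincar\'e complex with $[X]=[W]$, and
$\sigma(W)=[\mu]+\sigma(X)$.
\end{lemma}

\begin{proof}
We work in the homotopy category of $\calc_W(\IZ)$. Let $F$ be the free
module on $J$, placed in degree $k$. The spheres define a chain map
$f\colon F\to C_*(W)$ whose cone is $C_*(X)$. Let
$\beta\colon C_*(W)\to C^{n-*}(W)$ be inverse to the cap product. Then
$f^*\beta f=\mu$, so $\pi=\mu^{-1}f^*\beta$ is a left inverse of $f$. Hence
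$C_*(W)\simeq F\oplus D$, where $D$ is the fiber of $\pi$, and
$D\to C_*(X)$ is an equivalence.

The component $D\to F^*$ of $\beta$ is null-homotopic by construction, and
by symmetry so is the transposed component. Thus $\beta$ is block diagonal.
So is the cap product, with blocks $\mu^{-1}$ and an equivalence
$D^{n-*}\to D$. By naturality the second block is the cap product with
$[W]$ on $X$. Finally, $\mu^{-1}$ is isometric to $\mu$.
\end{proof}

\section{Local forms}\label{sec:forms}

\subsection{The rule}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Call a matrix over $W$ \emph{local} if it is bounded and each row and column
is determined by the oriented, ordered neighborhood of its simplex, both for
a radius depending only on $n$. Only finitely many such neighborhoods occur
in degree $\le\Delta$, so the entries of a local matrix are uniformly
bounded. Sums, products and transposes of local matrices are local.

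An acyclic carrier argument whose carriers are closed cells or closed stars
produces local matrices. Indeed, each step chooses a chain with given
boundary in a carrier, and we fix one choice for each ordered finite
complex and each cycle in it.

Let $\varphi\colon C^{n-*}(W)\to C_*(W)$ be the cap product defined by the
vertex order. It is local, and so is Steenrod's homotopy
$\varphi\simeq T\varphi$. Identify $C^{n-*}(W)$ with the chains of the dual
cell complex. The barycentric subdivision subdivides both $W$ and its dual
complex, and both subdivision maps have inverses and homotopies carried by
closed cells. This gives a local equivalence $C^{n-*}(W)\to C_*(W)$ with
local inverse and local homotopies. It is locally homotopic to $\varphi$,
because both maps are carried by closed stars and have the same
augmentation.

Put $D=C_*(W)\otimes\IZ^e$ and $\theta=\varphi\otimes q$. Then
$\theta+T\theta$ is locally homotopic to $\varphi\otimes(q+q^T)$. So its
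mapping cone $Z_*$ has a local contraction $h$. Replacing $h$ by $h\dd h$,
we may assume $h^2=0$. Over $\IR$ the form $E$ is diagonalizable, so
$(D,\theta+T\theta)$ represents $\sign(E)\cdot\sigma(W)$.

We use Ranicki's instant surgery obstruction
\cite[Proposition~4.3]{R1}, \cite{R2}. We have
$Z_{k+1}=D^k\oplus D_{k+1}$ and $Z_k=Z_{k+1}^*$. Up to signs on the
summands, the differential between them is $\Theta+\e\Theta^T$, where
\[
\Theta=\begin{pmatrix}\theta&\dd_D\\0&0\end{pmatrix}.
\]
It induces a nonsingular form on the cokernel $P$ of $Z_{k+2}\to Z_{k+1}$,
and this form represents the class of $(D,\theta+T\theta)$.

It remains to replace $P$ by a based module. Put
\[
V=Z_{k+1}\oplus Z_{k+3}\oplus\cdots,\qquad
O=Z_{k+2}\oplus Z_{k+4}\oplus\cdots,
\]
and let $\rho\colon V\to O$ be $\dd+h$ followed by the projection to $O$. The
complex $\cdots\to Z_{k+2}\to Z_{k+1}\to P\to0$ is contractible. Hence
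$\rho$ and the projection to $P$ give an isomorphism $V\cong P\oplus O$. Let
$I$ be the standard basis of $V\oplus O^*$, and define
\[
\psi\bigl((v,\xi),(v',\xi')\bigr)=\Theta(v_{k+1},v'_{k+1})+\xi(\rho v').
\]
This matrix is local, which gives (i) and (ii). The form $\psi+\e\psi^T$ is
isometric to the sum of the form on $P$ and the hyperbolic form on
$O\oplus O^*$. This gives (iii) and (iv).
\end{proof}

\subsection{Spreading a form over trees}

The following lemma lets us replace $\lambda$ by a form with entries $0$
and $\pm1$ and with at most three nonzero entries in each row.

\begin{lemma}\label{lem:trees}
Let $I$, $\psi$ and $\lambda=\psi+\e\psi^T$ be as in
Proposition~\ref{prop:local}. For $a\in I$ let $T_a$ be a tree with
oriented edges and uniformly bounded size, whose vertices and edges are
located at uniformly bounded distance from $s(a)$. For all $a,b\in I$
choose $|\psi_{ab}|$ pairs $(v,w)$ of leaves $v\in T_a$, $w\in T_b$, using
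no leaf twice.

Let $J$ be the set of all vertices and edges of the trees. Define a matrix
$\nu$ on $J$ as follows. For a chosen pair, $\nu(v,w)$ is the sign of
$\psi_{ab}$. If an edge $x$ ends at $v$, then $\nu(x,v)=1$. If it starts at
$v$, then $\nu(x,v)=-1$. All other entries are $0$. Then $\mu=\nu+\e\nu^T$
has a bounded inverse over $\IZ$, and $[\mu]=[\lambda]$.
\end{lemma}

\begin{proof}
Choose a root in each tree. Let $F_0$ be spanned by the vertices that are
not roots, and $F_1$ by the edges. The form vanishes on $F_1$. It pairs
$F_1$ with $F_0$ by the reduced incidence matrices of the trees, which are
invertible and of bounded size. So $F_0\oplus F_1$ is a nonsingular subform
with Lagrangian $F_1$.

Let $u_a$ be the sum of the vertices of $T_a$. It is orthogonal to $F_1$,
and $\mu(u_a,u_b)=\lambda_{ab}$. Adding to $u_a$ a suitable element of
$F_1$, of bounded support, makes it orthogonal to $F_0$ and does not change
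these values. The resulting vectors are a basis of the orthogonal
complement of $F_0\oplus F_1$.
\end{proof}

\section{Tiles}\label{sec:tiles}

\subsection{Subdivisions and collars}

A simplicial complex is \emph{ordered} if the vertices of each simplex are
ordered compatibly with passing to faces. Products of ordered complexes are
ordered. Let $\Sd$ be the twofold edgewise subdivision \cite{BHM,EG}. It
takes ordered complexes to ordered complexes, commutes with products and
preserves full subcomplexes. The iterate $\Sd^t$ is the $2^t$-fold edgewise
subdivision. In dimensions $\le n$ it has the following properties, with
$c$ independent of $t$.
\begin{itemize}
\item The identity $\Sd^tK\to K$ is $c2^{-t}$-Lipschitz.
\item The degree of $\Sd^tK$ at a point is at most $c$ times the degree of
$K$ at that point.
\end{itemize}
A \emph{collar layer} is $K\times[0,1]$, triangulated as $K$ at the bottom
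and as $\Sd K$ at the top. In between, the prisms over the simplices of $K$
are coned from their centers in order of dimension.

A \emph{gallery} in a triangulated manifold is a sequence of distinct top
simplices in which consecutive members share a face of codimension one. Any
two top simplices through a common point are joined by a gallery of top
simplices through that point.

\begin{definition}\label{def:shadow}
Let $N$ be a closed $d$-manifold that is a subcomplex of a complex $U$. We
say that $N$ \emph{shadows} $U$ if there are constants $b_r$ with the
following properties. Every point of $U$ is within $b_1$ of $N$. If the
endpoints of a path $\gamma$ in $U$ are within $r$ of top simplices
$\tau,\tau'$ of $N$, then a gallery in the $b_r$-neighborhood of $\gamma$
joins $\tau$ to $\tau'$.
\end{definition}

This holds if $U$ is a union of connected pieces of bounded diameter such
that each piece meets $N$ in a nonempty connected set, and any two pieces
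that meet also meet in $N$.

\subsection{Ports and relays}\label{subsec:relays}

Fix an ordered triangulated $k$-disc $D$ in which $\dd D$ is full and which
has a vertex $v_0$ whose closed star misses $\dd D$. Put $Q=D\times D$.

A \emph{port} in the boundary $N$ of a triangulated $n$-manifold is a copy
of $B=D\times\dd D$ in $N$ that belongs to a copy of $Q$ in the manifold.
The discs $\{x\}\times D$ are the \emph{slices} of $Q$.

Let $t$ be given, and choose a top simplex $\sigma_0$ of $\Sd^tD$ that
contains $v_0$. The \emph{tube} of the port is
\[
T=\sigma_0\times\Sd^t\dd D\ \subseteq\ \Sd^tB.
\]
It lies within $c2^{-t}$ of $\{v_0\}\times\dd D$, which is a subcomplex of
$N$ of codimension $k\ge2$. Choose a top simplex of $B$ containing a top
simplex of $T$, and call it the \emph{distinguished simplex} of the port.
It lies in the interior of $B$.

Suppose that $N$ has finitely many disjoint ports. The \emph{relay layer} is
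$\Sd^tN\times[0,1]$ together with one $k$-handle $\sigma_0\times\Sd^tD$ for
each port, attached along $T\times\{1\}$. These handles are the
\emph{relays}. In the outgoing boundary each tube is replaced by
$\dd\sigma_0\times\Sd^tD$. This is a union of \emph{blocks}
$\dd\sigma_0\times\sigma'$, one for each top simplex $\sigma'$ of $\Sd^tD$.
All blocks are isomorphic ordered complexes, whatever $t$ is. This is the
purpose of a relay: it trades a port that has become large for a block of
fixed size.

The outgoing boundary shadows the relay layer, with constants depending
only on $n$. As pieces take the prisms over the top simplices outside the
tubes, and each $\sigma_0\times\sigma'$ together with the prisms below it.
Blocks are connected because $k\ge2$.

\subsection{The tile layer}

Let $N$ be the outgoing boundary of a relay layer. Choose one block in each
relay. The \emph{cells} of $N$ are the chosen blocks and the remaining top
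simplices. A \emph{face} is a $(d-1)$-simplex common to two cells.

\begin{definition}\label{def:marking}
A \emph{marking} consists of a finite set of \emph{nodes} and a matrix $\nu$
on the nodes with entries $0,\pm1$, subject to the following conditions.
\begin{enumerate}
\item Each node is placed inside a cell or on a face. Each closed cell
contains at most $14$ nodes.
\item If $\nu(v,w)\ne0$, then $v\ne w$ and $\nu(w,v)=0$, and one of the two
nodes lies inside a cell that contains the other.
\item Each chosen block has exactly one node inside it, its \emph{belt
node}.
\item Some of the nodes inside simplices are declared \emph{port nodes}.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:tiles}
For every marking there is a triangulated cobordism $L$ from $N$ to an
ordered manifold $N^+$, obtained from $N\times[0,1]$ by attaching one
$k$-handle for each node, with the following properties.
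\begin{enumerate}
\item The core of the handle of $v$, together with a disc $\Delta_v$, forms
an embedded oriented sphere $S_v$. For a belt node, $\Delta_v$ is a vertical
cylinder together with a cocore $\sigma_0\times\{y\}$ of the relay, and the
orientation may be prescribed. For all other nodes
$\Delta_v\subseteq N\times[0,1]$. The intersection matrix of the $S_v$ is
$\nu+\e\nu^T$.
\item $L$ is a union of \emph{tiles} $L_Z$, one for each cell $Z$, taken from
a finite list that depends only on $n$. If $Z$ contains no node, then
$L_Z=Z\times[0,1]$.
\item The handle of each port node contains a copy of $Q$ whose slices are
cocores and whose port lies in $N^+$.
\item $N^+$ shadows $L$, with constants depending only on $n$.
\item $L$ deformation retracts onto the union of $N$ and the cores, within
tiles. Sending each core to the projection of $\Delta_v$ then gives a
$c$-Lipschitz retraction of $L$ to the relay layer.
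\end{enumerate}
\end{lemma}

\begin{proof}
In the interior of the ordered $(d-1)$-simplex fix $14$ disjoint framed
$(k-1)$-discs. Assign different ones to the nodes on each face.

Now consider a cell $Z$. For a node on a face, extend its $(k-1)$-disc to a
half of a $k$-disc in $Z$. For a belt node take the sphere
$\dd\sigma_0\times\{y\}$, with $y$ interior to $\sigma'$ and with the product
framing. For every other node inside $Z$ take a small $k$-disc. Choose all
of these disjoint.

For each nonzero entry $\nu(v,w)$ belonging to $Z$, push a finger of the
disc of one node around the boundary sphere of the other. This creates one
clasp, and we can choose its sign. The fingers follow disjoint arcs that
avoid the other discs.

The boundaries of the discs and the belt spheres now form a link of
$(k-1)$-spheres in $N$. Frame each boundary by a normal framing of its disc
that extends the fixed framings on the faces. Attach the handles along this
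link in $N\times\{1\}$, and push the interiors of the discs into
$N\times[0,1]$. Each clasp gives one transverse intersection point, and
there are no others. Each $S_v$ has trivial normal bundle. This proves (i).

Cut $L$ along the faces. Over a face $F$ we find $F\times[0,1]$ with one
$(k-1)$-handle for each node on $F$. Over a cell $Z$ we find a compact PL
manifold $L_Z$. Only finitely many patterns of nodes, signs and
orientations can occur in a cell, and we make all choices once for each
pattern.

We triangulate using the fact that a triangulation of a codimension zero
submanifold of the boundary of a compact PL manifold extends over the
manifold \cite{Arm}. First triangulate the pieces over the faces, keeping
the product triangulation on $F\times\{0\}\cup\dd F\times[0,1]$. Next choose
a copy of $Q$ in the handle of each port node, namely a small disc in the
core times the cocore. Then triangulate the rest of $L_Z$, keeping
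$Z\times\{0\}$, the pieces over the faces, and the copies of $Q$.

After each extension, take a derived subdivision relative to the part that
was kept. Order the new vertices after the old ones, by dimension. The kept
part is then full, so the tiles glue to an ordered simplicial complex.
Faces and cells without nodes keep the product triangulation. This proves
(ii) and (iii).

The outgoing part of each tile is connected, since the attaching spheres
have codimension $k\ge2$. Tiles that meet also meet in $N^+$, above a common
vertex of their cells. This proves (iv). For (v), choose PL deformations and
retractions first over the faces and then over the cells, once for each
pattern.
\end{proof}

\section{General position}\label{sec:gp}

The next lemma says that a graph which crowds a triangulation $K$-fold can
be untangled at a scale polynomial in $K$. It is a crude form of the thick
embeddings of Kolmogorov and Barzdin \cite{KB}.

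\begin{lemma}\label{lem:gp}
Let $N$ be a closed ordered $d$-manifold with disjoint ports. Let $\Gamma$ be
a finite simple graph of valence $\le3$. Assign a top simplex of $N$ to each
vertex, so that adjacent vertices go to equal or adjacent simplices and no
simplex receives more than $K\ge1$ vertices. For each port let a
\emph{terminal vertex} be given that goes to its distinguished simplex.

There is $c$ such that for $2^t\ge cK^9$ we can choose in $\Sd^tN$:
\begin{itemize}
\item distinct top simplices for the vertices, inside the assigned ones;
\item for each edge, a gallery between the simplices of its endpoints,
inside the assigned simplices;
\item for each terminal vertex, a gallery from its simplex to the tube of
its port, inside the distinguished simplex.
\end{itemize}
These choices have the following properties.
\begin{enumerate}
\item Each top simplex occurs in at most four galleries.
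\item The only chosen simplices in the tubes are the last members of the
terminal galleries.
\item Each chosen closed simplex misses the codimension two skeleton of $N$
or lies in the interior of a port.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a point of a top simplex or of a $(d-1)$-simplex of $N$ \emph{central}
if its barycentric coordinates there are all at least $1/(2n)$. We use only
central points whose coordinates lie in $\frac1M\IZ$, for an integer $M$ to
be chosen.

For each edge whose endpoints go to different simplices, choose a point on
their common face, all of these points distinct. Then choose, one after the
other, a point in the assigned simplex for each vertex. We require it to
avoid the affine span of any three earlier points of that closed simplex.
There are at most $cK^3$ such spans. They are proper because $d\ge3$, so each
contains a fraction at most $c/M$ of the available points. Thus the choice is
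possible with $M\le cK^3$.

Join the points by straight segments, one or two for each edge. Consider two
segments in one simplex with no common endpoint. At most two of their four
endpoints lie on faces, so the four points are affinely independent. Some
$3\times3$ minor of their differences is therefore at least $M^{-3}$ in
absolute value, and the segments are at least $M^{-3}/c$ apart.

Let $2^t\ge cK^9$ with $c$ large. Then a simplex of $\Sd^tN$ contains at most
one of the vertex points, and it meets only segments that pairwise share an
endpoint. So it meets the paths of at most three edges. The segments keep a
distance $\ge1/c$ from the codimension two skeleton. Hence the simplices
meeting them miss that skeleton and the tubes. For each vertex choose a top
simplex containing its point. For each edge choose a gallery among the
simplices that meet its path.

Finally, join each terminal vertex by a segment to a point that is interior
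to both the tube and the distinguished simplex. Choose a gallery along this
segment, and stop when it first enters the tube. Each simplex of $N$ contains
at most one such gallery.
\end{proof}

\section{Construction of the manifold}\label{sec:construction}

\subsection{The induction structure}

We construct compact oriented manifolds $W_0\subseteq W_1\subseteq\cdots$
with ordered boundaries $N_j$, and put $W=\bigcup_jW_j$. Let $W_0$ be an
$n$-simplex, with no ports. For $j\ge1$, \emph{stage $j$} adds a \emph{slab}
$S_j$ to $W_{j-1}$. The slab has three parts:
\begin{itemize}
\item a \emph{collar} of $t$ collar layers, from $N_{j-1}$ to
$\Sd^tN_{j-1}$;
\item the relay layer for the ports of $N_{j-1}$;
\item the tile layer of a marking, whose port nodes give the ports of
$N_j$.
\end{itemize}
The number $t$ is the same at all stages. Let $A_j$ be the union of the last
two layers, and put $A_0=N_0$. Vertices of $W$ are totally ordered as they are
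created.

We will use only \emph{admissible} markings. This means that every cell
containing a node is a block, or is a closed simplex that misses the
codimension two skeleton of $N_{j-1}$ or lies in the interior of a port.

\begin{lemma}\label{lem:degree}
There is $\Delta=\Delta(n)$ that bounds the degree of $W$, for every $t$ and
all admissible markings.
\end{lemma}

\begin{proof}
Call a point of $N_j$ \emph{new} if it lies in a relay of stage $j$ or in a
tile of stage $j$ whose cell contains a node. The relays and these tiles
touch $\Sd^tN_{j-1}$ only off the codimension two skeleton of $N_{j-1}$ or in
the interior of ports. There $N_{j-1}$ has degree at most $2$, or has the
degree of $B$. So $\Sd^tN_{j-1}$ has degree $\le c$ there. The relays have
degree $\le c$, and the tiles come from a finite list. Hence $N_j$ has degree
$\le c$ at its new points, independently of the earlier stages.

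Given any $x\in N_j$, let $l\le j$ be the last stage at which $x$ was new, or
$l=0$ if there is none. The top simplices containing $x$ are those of
$\Sd^{t(j-l)}N_l$ containing $x$. Their number is at most $c$ times the degree
of $N_l$ at $x$. So all $N_j$ and all their edgewise subdivisions have degree
$\le c$. The claim for $W$ follows from the description of the layers.
\end{proof}

We now fix this $\Delta$, and then $R_0$ from Proposition~\ref{prop:local}.
Choose $r\le C$ such that a path crossing $r$ collar layers has length greater
than $R_0+2$. We require $t>2r$; further lower bounds for $t$ follow below.

Let $U_j$ be the union of $A_j$ and the $r$ collar layers on either side of it.
For $j=0$ use $W_0$ in place of the inner layers. By
Section~\ref{subsec:relays} and Lemma~\ref{lem:tiles}~(iv), $N_j$ shadows both
$A_j$ and $U_j$, with constants that do not depend on $t$.

Let $I_j$ be the set of indices $a$ whose simplex $s(a)$ lies in $W_{j-1}$ but
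not in $W_{j-2}$, where $W_{-1}=\emptyset$. As soon as the collar of stage $j$
is built, Proposition~\ref{prop:local}~(ii) determines $I_j$ and all entries of
$\psi$ on $I_1\cup\dots\cup I_j$. Later stages cannot change them. Call $a$ and
$b$ \emph{coupled} if $\psi_{ab}\ne0$ or $\psi_{ba}\ne0$. Indices in $I_j$ are
coupled only to indices in $I_{j-1}\cup I_j\cup I_{j+1}$.

Stage $j$ will realize the couplings of $I_j$ with $I_{j-1}\cup I_j$. It will
also create one port for each $a\in I_j$, to be used at stage $j+1$.

\subsection{Moving the form to the boundary}

Suppose that $S_{j-1}$ and the collar of stage $j$ are built. Let
$\pi\colon S_{j-1}\to A_{j-1}$ be the identity on $A_{j-1}$, and let it
project the collar onto its outgoing end. For $a\in I_j$ choose a top simplex
$\tau_a$ of $N_{j-1}$ within distance $c$, in $A_{j-1}$, of a point of
$\pi(s(a))$. For $j=1$ choose $\tau_a$ arbitrarily. We will put the port node
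of $a$ into a subdivision simplex of $\tau_a$.

For $b\in I_{j-1}$, write $\tau_b^+\subseteq N_{j-1}$ for the distinguished
simplex of the port of $b$. For $a\in I_j$ put $\tau_a^+=\tau_a$.

\begin{lemma}\label{lem:load}
For each coupled pair $a\in I_j$, $b\in I_{j-1}\cup I_j$ there is a gallery in
$N_{j-1}$ from $\tau_a^+$ to $\tau_b^+$, within distance $Ct$ of $s(a)$ in $W$.
Each top simplex of $N_{j-1}$ occurs in at most $Ct$ of these galleries, and
equals $\tau_a^+$ for at most $Ct$ indices.
\end{lemma}

\begin{proof}
The case $j=1$ is clear, so let $j\ge2$. We first find a path $\gamma$ in
$S_{j-1}$ that starts at $s(a)$ and stays within distance $C$ of it in
$S_{j-1}$.

Let $b\in I_j$. Take a path of length $\le R_0$ from $s(a)$ to $s(b)$. Its parts
outside $S_{j-1}$ lie in $U_{j-1}$ or $U_{j-2}$. By shadowing we can replace
them with paths of length $\le C$ in $N_{j-1}$ or $N_{j-2}$. This gives $\gamma$.

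Let $b\in I_{j-1}$. Then $s(b)$ is within $R_0$ of $N_{j-2}$, so a path of
length $\le C$ in $U_{j-2}$ joins $s(b)$ to $\tau_b$. By shadowing again, we
find $\gamma$ ending at a point $y\in\tau_b$ below the port of $b$. The point
$\pi(y)$ is within distance $c$ of $\tau_b^+$ in $A_{j-1}$.

In both cases the endpoints of $\pi\circ\gamma$ are within $c$ of $\tau_a^+$ and
$\tau_b^+$. Since $N_{j-1}$ shadows $A_{j-1}$, we obtain a gallery in the
$c$-neighborhood of $\pi\circ\gamma$. The map $\pi$ moves points by at most $ct$,
which gives the distance bound.

Suppose that a top simplex $\tau$ occurs in this gallery or equals $\tau_a$.
Then $s(a)$ is within distance $C$ of the preimage under $\pi$ of the
$c$-neighborhood of $\tau$. This preimage meets at most $c$ simplices in
$A_{j-1}$ and in each of the $t$ collar layers. So there are at most $Ct$
possible $a$, and each has at most $C$ couplings.
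\end{proof}

The number of galleries through a simplex thus grows linearly in $t$, while the
room in $\Sd^tN_{j-1}$ grows exponentially.

\subsection{Carrying out the induction step}

For each $a\in I_{j-1}\cup I_j$ take a tree $T_a^j$ of valence $\le3$ with at
most $C$ vertices, all assigned to $\tau_a^+$. Give it one special leaf, called
the \emph{port leaf} if $a\in I_j$ and the \emph{terminal leaf} if
$a\in I_{j-1}$.

For each entry $\psi_{ab}$ to be realized at this stage, provide $|\psi_{ab}|$
pairs of further leaves, in $T_a^j$ and $T_b^j$. Prolong one leaf of each pair
along the gallery of Lemma~\ref{lem:load}, so that both leaves are assigned to
the same simplex. Identify the two leaves of each pair. After subdividing edges
if necessary, we obtain a simple graph $\Gamma$ of valence $\le3$ with at most
$K=Ct$ vertices in each simplex.

We require $t$ to be so large that
\[
2^t\ge c\,(Ct)^9 ,
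\]
where $c$ is the constant of Lemma~\ref{lem:gp}. This is possible because $C$
does not depend on $t$ or $j$. Apply Lemma~\ref{lem:gp} and attach the relay
layer. Each terminal gallery enters its tube through a face. In the outgoing
boundary this face bounds a block. Choose that block, and let it replace the
last simplex of the gallery.

Now separate the paired leaves again. Extend each terminal leaf by an edge
along its terminal gallery, ending in a new vertex inside the block. Subdivide
the edges so that each has one vertex in every cell of its gallery. We keep the
name $T_a^j$ for the resulting trees, and orient their edges.

The nodes of our marking are the vertices and edges of these trees. A vertex
lies inside its cell, and an edge lies on the face it crosses. The vertices in
blocks are the belt nodes, and the port leaves are the port nodes. Define $\nu$
as in Lemma~\ref{lem:trees}.

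A closed cell meets at most four galleries. Each contributes at most one
subdivision vertex and two edges, and at most two further nodes come from a
vertex of $\Gamma$. So there are at most $14$ nodes in the cell. The marking is
admissible by Lemma~\ref{lem:gp}~(iii). Attach its tile layer. This completes
stage $j$.

\begin{proof}[Proof of Theorem~\ref{thm:W}~(i) and (ii)]
For $a\in I_j$, join the port leaf of $T_a^j$ to the belt vertex of $T_a^{j+1}$
by one more edge. Call the resulting tree $T_a$. The new edge corresponds to the
relay on the port of $a$.

Choose an interior point $x$ of $\sigma_0$. The sphere $S_v$ of this edge is the
union of the core $\{x\}\times D$ of the relay, the vertical cylinder below its
boundary, and the slice $\{x\}\times D$ of $Q$. It has trivial normal bundle. The
slice is a cocore of the handle of the port leaf. So $S_v$ meets the sphere of
the port leaf once. It also meets the sphere of the belt vertex once, in the
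relay, and it meets no other sphere.

Orient $S_v$, and then the sphere of the belt vertex, so that these two
intersection numbers are those required in Lemma~\ref{lem:trees}. Together with
Lemma~\ref{lem:tiles}~(i), this shows that the intersection matrix of all the
spheres is the matrix $\mu$ of Lemma~\ref{lem:trees}.

Each $T_a$ lies within a distance of $s(a)$ that is bounded in terms of $n$, $E$
and $t$. As $W$ has bounded degree and each cell has boundedly many nodes, the
trees have uniformly bounded size. So Lemma~\ref{lem:trees} gives (ii).

The spheres come in finitely many PL types, since $t$ is fixed. Choose a
simplicial approximation $f_v$ once for each type. Then (i) holds.
\end{proof}

\section{The large scale geometry}\label{sec:geometry}

In this section constants may depend on $t$, except those called $c$.

\subsection{Retractions}

Let $\widehat X$ be obtained from $W$ by attaching a $(k+1)$-cell along each
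sphere, in the following position. For a relay we use $S_v$ itself. For a node of
a tile layer we use the union of the core and the projection of $\Delta_v$ to the
relay layer. We regard each cell as located at its sphere.

These attaching maps are homotopic to the $f_v$ by homotopies of bounded size. So
$\widehat X$ and $X$ are homotopy equivalent relative to $W$, by maps and
homotopies that move points a bounded distance. Let $\widehat X_j$ be the union of
$W_j$ and the cells for the handles of stages $\le j$.

\begin{lemma}\label{lem:retract}
If $t$ is large enough in terms of $n$, there are retractions
$r_j\colon W_j\to W_{j-1}$, for $j\ge1$, with the following properties.
\begin{enumerate}
\item $r_j$ restricts to a $c$-Lipschitz map $S_j\to A_{j-1}$, and to a
$\frac12$-Lipschitz map $A_j\to A_{j-1}$, for the path metrics of these
complexes.
\item $r_j$ extends to a retraction $\widehat X_j\to\widehat X_{j-1}$ that is
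homotopic to the identity through uniformly bounded tracks. It maps each new
closed cell to a subset of $A_{j-1}$ of uniformly bounded diameter.
\end{enumerate}
\end{lemma}

\begin{proof}
First retract the tile layer to the relay layer by
Lemma~\ref{lem:tiles}~(v). Then project the collar and the product part of the
relay layer to $N_{j-1}$. Map each relay by the inclusion
\[
\sigma_0\times\Sd^tD\ \subseteq\ \Sd^tQ\ \longrightarrow\ Q\ \subseteq\ A_{j-1}.
\]
The last two maps agree on the tubes. On the relay layer both are
$c2^{-t}$-Lipschitz. This proves (i) for large $t$.

For (ii), deform the tile layer onto its incoming boundary and its cores. Each of
these cores is a free face of its $(k+1)$-cell, so the cell collapses onto the
projection of $\Delta_v$. Next deform the collar and the relay layer onto the
union of $N_{j-1}$, the cores of the relays and the cylinders below them. The
cell of each relay then collapses onto a slice of $Q$.

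All four deformations have bounded tracks. The resulting retraction differs from
$r_j$ only on the relays and on the product regions below them. Both maps send
these into the balls $\sigma_0\times D\subseteq Q$, and they agree on the frontier
of these regions. So they are homotopic through bounded tracks, and the homotopy
extends over the cells.
\end{proof}

This is the last condition on $t$, which we now fix.

\subsection{Uniform contractibility}

\begin{proof}[Proof of Theorem~\ref{thm:W}~(iv)]
It suffices to treat $\widehat X$. A ball of given radius lies in a connected
subcomplex $Y$ with a bounded number $R$ of cells. Let $j_0$ and $j_1$ be the first
and the last stage at which a cell of $Y$ is added. Then $j_1-j_0$ is bounded in
terms of $R$.

Let $m$ be an integer to be chosen. If $j_0\le m+1$, then $Y$ lies in a subcomplex
$\widehat X_j$ with $j$ bounded. That subcomplex is finite, and it is contractible
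by Lemma~\ref{lem:retract}~(ii).

Otherwise apply $r_{j_0-m}\circ\dots\circ r_{j_1}$ to $Y$. This map is homotopic to
the inclusion through tracks bounded in terms of $R$ and $m$. A closed cell of stage
$j$ is fixed until $r_j$ sends it to a subset of $A_{j-1}$ of bounded diameter. Each
of the at least $m$ remaining retractions halves that diameter. So the image of $Y$
has diameter at most a constant times $R2^{-m}$. Choose $m$, depending only on $R$,
so large that every set of this diameter lies in an open star. The image then
contracts in that star.
\end{proof}

\subsection{Hyperbolicity and the coarse coordinate}

\begin{proof}[Proof of Theorem~\ref{thm:W}~(iii)]
The argument for hyperbolicity is the familiar one for hyperbolic fillings. Let
$\mathcal T$ be the mapping telescope of $A_0\leftarrow A_1\leftarrow\cdots$. Its
cylinders have height one, and the length of a path is the sum of its horizontal
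and vertical lengths.

Send a point of $S_j\setminus N_{j-1}$ to its image under $r_j$ at level $j-1$, and
send $W_0$ to a point at level $0$. In the other direction, send the cylinder over
$A_j$ to $A_j\subseteq W$. By Lemma~\ref{lem:retract} these maps are coarsely
Lipschitz and coarsely inverse to each other. So $W$ is quasi-isometric to
$\mathcal T$.

For $x\in A_j$ and $l\le j$ let $x_l\in A_l$ be the image of $x$ under the
retractions. Let $\delta$ be the diameter of $A_0$. For $x\in A_j$ and
$y\in A_{j'}$ let $m(x,y)$ be the largest $l\le\min(j,j')$ for which $x_l$ and $y_l$
are within $\delta$ in $A_l$. Since the retractions halve distances,
\[
m(x,z)\ge\min\{m(x,y),m(y,z)\}-1 .
\]
Clearly $d_{\mathcal T}(x,y)\le j+j'-2m(x,y)+\delta$.

Conversely, consider a path from $x$ to $y$. Let $H$ be its horizontal length, and
let $l$ be the integer part of its lowest height. Its vertical length is at least
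$j+j'-2l-2$. The points $x_l$ and $y_l$ are within $H$ in $A_l$, so
$m(x,y)\ge l-1-\log_2(1+H/\delta)$. The length of the path is therefore at least
\[
j+j'-2m(x,y)-4+H-2\log_2(1+H/\delta).
\]
The last two terms together are bounded below independently of $H$. Hence $m(x,y)$
differs by a bounded amount from the Gromov product based at a point of $A_0$. The
inequality for $m$ shows that $\mathcal T$ is hyperbolic, and so is $W$.

Finally, identify $W_0$ with the unit ball of $\IR^n$, preserving orientation, by a
bi-Lipschitz homeomorphism. Let $p$ be this identification on $W_0$, and for
$x\in S_j$ put
\[
p(x)=\bigl(1+d(x,W_0)\bigr)\cdot(r_1\circ\dots\circ r_j)(x).
\]
On $S_j$ the first factor is $1$-Lipschitz and at most a constant times $j$. The
second factor is a unit vector and is $c2^{-j}$-Lipschitz. So $p$ is Lipschitz. It is
proper, and it is a homeomorphism over the open unit ball. Thus it is a coarse
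coordinate of degree one.
\end{proof}

\end{document}
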